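\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec}
\usepackage[margin=2cm]{geometry}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}[.]
\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rq}[Th]{Remark}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\dr}{\,\mathrm{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}

\title{Well-posedness of Vlasov characteristics under half a derivative of regularity on the force field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Newton's equation is well-posed in the sense of DiPerna--Lions, in any dimension, when the force has half a derivative in $L^2$ with respect to the position. The Besov endpoint is included, so the result covers $H^{1/2}$, $C^{1/2}$ and bounded $BV$ forces. This lowers the exponent $3/4$ of Champagnat--Jabin. We also show that $1/2$ is sharp, even for time-independent potentials in the plane. The proof yields an improved averaging lemma, from which we deduce that bounded, compactly supported solutions to Vlasov--Riesz systems with a locally integrable force kernel are Lagrangian.
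\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the motion of particles in a rough force field. Given $d\geq1$ and $T>0$, we consider Newton's equation and the associated Vlasov equation,
\begin{gather}
\dot X=V,\qquad \dot V=F(t,X,V), \tag{N}\label{N}\\
\partial_tf+v\cdot\nabla_xf+\nabla_v\cdot(Ff)=0, \tag{V}\label{Vl}
\end{gather}
on $[0,T]\times\R^d_x\times\R^d_v$, in the following setting.
\begin{itemize}
\item $f\geq0$ is the density of particles. We write $z=(x,v)$ and $Z=(X,V)$.
\item The force is regular in $v$. We fix an integer $m>d/2+1$ and view $F(t,x)$ as an element of $\V:=H^m(\R^d_v,\R^d)\subset C^1_b$.
\item The force is rough in $(t,x)$. For $0<s<1$, with norms taken in $L^2([0,T]\times\R^d_x,\V)$, let
\[ \|F\|_s:=\|F\|_{L^2}+\sup_{e\neq0}|e|^{-s}\|F(t,x+e)-F(t,x)\|_{L^2}. \]
We write $F\in\B^s$ if $\|\chi F\|_s<\infty$ for all $\chi\in C_c^\infty(\R^{2d})$. No regularity in time is required.
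\end{itemize}
We ask for which $s$ the condition $F\in\B^s$ determines the flow. The answer is $s\geq1/2$ (see Theorems \ref{Th} and \ref{ThInsta}). The setting includes three classical examples.
\begin{itemize}
\item \textit{Forces independent of the velocity.} The class $\B^{1/2}$ contains $L^2_tH^{1/2}_x$, $L^2_tC^{1/2}_x$ and $L^\infty\cap L^1_tBV_x$.
\item \textit{Lorentz forces.} Here $F=E+v\times B$, and the assumption bears on $(E,B)$.
\item \textit{Geodesic equations.} Here $F^i=-\Gamma^i_{jk}(x)v^jv^k$, and the assumption bears on the Christoffel symbols.
\end{itemize}

\subsection{Overview of the main issues}
The difference $y=X'-X$ of two nearby trajectories formally solves $\ddot y=\nabla F(t,X)y$. For $s<1$, the coefficient is not a function. Along straight lines, however, integration in time gains half a derivative. Indeed, the dual form of the averaging lemma \cite{GLPS} states that, for $G$ localised at frequency $\lambda$,
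\[ \Big\|\int_0^TG(t,x+tv)\dr t\Big\|_{L^2(\R^d\times\{|v|\leq R\})}\lesssim\lambda^{-1/2}\|G\|_{L^2_{t,x}}. \]
This suggests the threshold $s=1/2$. Two obstacles stand in the way.
\begin{enumerate}[label=(\roman*)]
\item\label{it1} Trajectories are not straight. Under a bounded force, they stay within $\lambda^{-1}$ of a line only for a time $\lambda^{-1/2}$, and the gain drops to $\lambda^{-1/4}$. To do better, one needs to know that neighbouring particles move almost freely relative to each other. This is the very stability property that we want to prove.
\item\label{it2} For $s=1/2$, each of the $k\sim\log(1/|y|)$ dyadic blocks of frequency below $1/|y|$ contributes the same amount. Together with the loss in our averaging estimate, this gives $\nabla F$ an effective size $k^{3/2}$, whereas the usual Osgood argument stops at about $k$.
\end{enumerate}

\subsection{Previous works on flows of rough force fields}
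The theory was founded by DiPerna--Lions \cite{DL} for Sobolev vector fields. It was extended to $BV$ coefficients by Bouchut \cite{Bou} for the Vlasov equation, and by Ambrosio \cite{Amb} in general. Crippa--De Lellis \cite{CDL} introduced the logarithmic functional that we use to measure stability. For general divergence-free fields, one derivative is essentially necessary \cite{Dep}.

Less is needed for \eqref{N}. If $d=1$ and $F=F(x)$, the conservation of energy replaces any differentiability assumption \cite{BD,Hau}. The closest result to ours is due to Champagnat--Jabin \cite{CJ}, who constructed the flow in any dimension for $F=F(x)\in H^{3/4}\cap L^\infty$. Their one-dimensional analysis points to $1/2$ as the limit for estimates of this kind. For relativistic particles, Jabin--Masmoudi \cite{JM} exploited the wave structure of the electromagnetic field. To our knowledge, the exponent $3/4$ had not been lowered for general forces, and the threshold for uniqueness was unknown.

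\subsection{Key ideas}
We deal with \ref{it2} through the approximate diagonalisation used by Bigorgne for Vlasov--wave systems \cite[Section~1.4]{Big}. For a system of inequalities $\dot g_1\lesssim\mathbf a g_2$, $\dot g_2\lesssim g_1$ along a characteristic, he estimates $g_1+\sqrt{\mathbf a}\,g_2$ with a weight adapted to that characteristic. The growth is then governed by $\int\sqrt{\mathbf a}$. Related anisotropic distances appear in \cite{LP,Iac}.

Since $\nabla F$ is only a distribution here, we first integrate the force along the trajectory, as in the averaged fields of Catellier--Gubinelli \cite{CG}. After a correction of the relative velocity, we obtain a system of the previous form. Its diagonalisation, with a weight depending on the trajectory and on the time interval, turns $k^{3/2}$ into $k^{3/4}=o(k)$.

The same estimate allows us to resolve the circularity in \ref{it1}. We prove the averaging lemma along the true flow with a Morawetz functional on pairs of trajectories. Our multiplier is a physical space version of the commutator of Jabin--Lin--Tadmor \cite{JLT}, and two-particle Morawetz multipliers also appear in the work of Nam--Nguyen \cite{NN} on mean-field limits. The functional only involves the relative motion of two particles during an encounter, so its error terms are controlled by the averaged fields. By duality, these are in turn controlled by the \emph{square root} of the quantity being estimated, and the argument closes without any smallness assumption.

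\subsection{Notation}
The letters $\lambda,\mu$ denote elements of $\{1,2,4,\dots\}$, and $k_\lambda:=1+\log\lambda$. For $\lambda\geq2$, $P_\lambda$ is the Fourier projection in $x$ onto $\{\lambda/2<|\xi|\leq\lambda\}$, while $P_1$ projects onto $\{|\xi|\leq1\}$. We set $J_\ell(t):=[t-\ell,t+\ell]$, and $nJ$ is the concentric dilate of an interval $J$. The ball of radius $R$ centred at the origin is $B_R$. Hilbert spaces are real and separable.

\subsection{Main result}
We begin with the notions of solution.

\begin{Def}
A generalised flow is a finite Borel measure $\eta$ on $\Gamma:=C([0,T],\R^{2d})$, concentrated on absolutely continuous solutions to \eqref{N}, such that for some $M$ the law of $Z(t)$ has a density bounded by $M$ for every $t$. It is an $(M,R)$-flow if moreover $\sup_t|Z(t)|\leq R$ almost everywhere.

A bounded solution to \eqref{Vl} is a nonnegative distributional solution $f\in L^\infty([0,T],L^1\cap L^\infty)$, weakly-$*$ continuous in time, such that $(1+|z|)^{-1}|F|f\in L^1$.
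\end{Def}

By the superposition principle \cite[Theorem~3.4]{AC}, every bounded solution is the family of time marginals of a generalised flow. Conversely, the time marginals of an $(M,R)$-flow form a bounded solution.

\begin{Th}\label{Th}
Let $d\geq1$ and $F\in\B^{1/2}$.
\begin{enumerate}[label=(\alph*)]
\item For all $M,R>0$, there exists $C>0$ with the following property. If $\pi$ is a measure on $\Gamma\times\Gamma$ whose marginals are $(M,R)$-flows, if $0<\delta\leq1/2$, and if $|Z(0)-Z'(0)|\leq\delta$ holds $\pi$-almost everywhere, then
\begin{equation}\label{eq:stab}
\int\log\Big(1+\delta^{-1}\sup_{[0,T]}|X-X'|\Big)\dr\pi\leq C|\log\delta|^{3/4}.
\end{equation}
\item A generalised flow is determined by its initial density, and it charges a single trajectory from almost every initial point. In particular, \eqref{Vl} has at most one bounded solution with a given initial datum.
\item Assume further that $\nabla_v\cdot F\in L^1_tL^\infty_z$ and $(1+|z|)^{-1}F\in L^1_tL^1_z+L^1_tL^\infty_z$. Then there is a unique regular Lagrangian flow, that is, a map $\mathbf Z$ such that $\mathbf Z(\cdot,z)$ solves \eqref{N} with datum $z$ for almost every $z$, and $\mathbf Z(t,\cdot)_\#\mathrm dz\leq C\mathrm dz$. For $0\leq f_0\in L^1\cap L^\infty$, the bounded solution exists and equals $\mathbf Z(t,\cdot)_\#f_0$. If $\nabla_v\cdot F=0$, then $f(t)$ and $f_0$ are equimeasurable.
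\end{enumerate}
\end{Th}

The proof gives an averaging lemma which is also valid below the threshold. Treating the force term as a source only yields the exponent $1/4$ \cite{DLVM}.

\begin{Th}\label{ThAve}
Let $0<s\leq1/2$, $F\in\B^s$, and let $f$ be a compactly supported bounded solution to \eqref{Vl}. Then $\rho:=\int f\dr v$ satisfies
\[ \|P_\lambda\rho\|_{L^2([0,T]\times\R^d)}\lesssim k_\lambda^{1/2}\lambda^{-\frac{1+s}{3}}. \]
\end{Th}

\begin{Cor}\label{CorRiesz}
Let $d\geq2$ and $0<\alpha<d-1$. Every compactly supported bounded solution to the Vlasov--Riesz system, namely \eqref{Vl} with $F=\pm\nabla|x|^{-\alpha}*\rho$, is transported by the regular Lagrangian flow of its own force field and remains equimeasurable with its initial datum.
\end{Cor}

\begin{Rq}
Theorem \ref{Th} does not contain the results of \cite{DL,Bou} for unbounded $W^{1,1}$ or $BV$ forces, and Corollary \ref{CorRiesz} does not assert uniqueness for the nonlinear system. We make no claim of optimality for the power of the logarithm in \eqref{eq:stab}, nor for the exponent in Theorem \ref{ThAve}.
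\end{Rq}

\subsection{Non-uniqueness under weaker assumptions}
The exponent $1/2$ cannot be lowered, even for autonomous Hamiltonian systems and in the H\"older scale.

\begin{Th}\label{ThInsta}
Let $d\geq2$ and $0<s<1/2$. There exists $U\in C^{1,s}_c(\R^d)$, smooth outside a hyperplane, such that \eqref{Vl} with $F=-\nabla U$ has two distinct compactly supported bounded solutions on $[0,4]$ with the same initial datum.
\end{Th}

\section{Preparatories}\label{SecPrep}

\subsection{Localisation}\label{SubLoc}
In Sections \ref{SecPrep}--\ref{SecStab}, we fix $0<s\leq1/2$, $F\in\B^s$ and an $(M,R)$-flow $\eta$. After multiplying $F$ by a cutoff equal to $1$ on $B_R$, we may assume $\|F\|_s<\infty$. Constants depend only on $(d,m,s,T,M,R,\|F\|_s)$.

We extend $F$ by $0$ outside $[0,T]$, and the trajectories by free motion. For every $t\in\R$, the law of $Z(t)$ then has a density bounded by $M$ and supported in $\{|v|\leq R\}$. Hence the total mass of $\eta$ and the density of $X(t)$ are bounded by a constant.

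Let $F_\mu:=P_\mu F$. By Plancherel's theorem,
\begin{equation}\label{eq:LP}
\|F_\mu\|_{L^2(\R\times\R^d,\V)}\lesssim\mu^{-s}.
\end{equation}
Thus, for $\eta$-almost every trajectory, the series $\sum_\mu F_\mu(\cdot,X(\cdot))$ converges absolutely in $L^2(\R,\V)$ to $F(\cdot,X(\cdot))$. We discard the other trajectories.

\subsection{Averaged fields}
The following quantities play the role of a Lipschitz constant of the force along a trajectory, at distances larger than $1/\lambda$.

\begin{Def}
Given a trajectory, $t_0,t\in\R$ and $0<\ell\leq1$, let
\begin{gather*}
A_\mu(t_0,t,y):=\int_{t_0}^tF_\mu(r,X(r)+y)\dr r,\qquad a_\mu(t_0,t):=\big\|y\mapsto A_\mu(t_0,t,y/\mu)\big\|_{H^m(B_2,\V)},\\
L_\lambda(t_0,t):=\|F(t,X(t))\|_\V+\sum_\mu\min(\mu,\lambda)a_\mu(t_0,t),\qquad N_\lambda(t_0,\ell):=\Big(\ell\int_{J_\ell(t_0)}L_\lambda(t_0,t)^2\dr t\Big)^{1/2}.
\end{gather*}
We also set
\[ D(\lambda,\ell):=\int_\R\int N_\lambda(t_0,\ell)\dr\eta\dr t_0. \]
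\end{Def}

The Sobolev embedding and the Cauchy--Schwarz inequality give
\begin{gather}
\|A_\mu(t_0,t,y)\|_\V+\mu^{-1}\|\nabla_yA_\mu(t_0,t,y)\|_\V\lesssim a_\mu(t_0,t)\qquad\text{for }|y|\leq2/\mu,\label{eq:Sob}\\
\int_{J_\ell(t_0)}L_\lambda(t_0,t)\dr t\leq\sqrt2\,N_\lambda(t_0,\ell).\label{eq:CS}
\end{gather}

\subsection{Velocity averages}\label{SubAve}
Let $\Hh$ be a Hilbert space and $h\colon\Gamma\to\Hh$ a Borel function with $\|h\|\leq1$. We denote by $g_t$ the density of the image of $h\eta$ under $Z\mapsto Z(t)$, and we set $\rho^h_t:=\int g_t\dr v$. Then $\|g_t(z)\|\leq M$, $g_t$ is supported in $\{|v|\leq R\}$, and both $g_t$ and $\rho_t^h$ are bounded in $L^1\cap L^\infty$.

\begin{Def}
For an interval $J$ and $0<\tau\leq1$, let
\[ e_\lambda(J):=\sup_{\Hh,h}\int_{J\cap[0,T]}\|P_\lambda\rho^h_t\|_{L^2}^2\dr t,\qquad E(\lambda,\tau):=\frac\lambda\tau\int_\R e_\lambda(J_\tau(t))\dr t. \]
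\end{Def}

The function $e_\lambda$ is monotone and subadditive, and $e_\lambda(J)\lesssim|J\cap[0,T]|$. In particular, it depends continuously on the endpoints of $J$. Covering $J_{\tau'}(t)$ by at most $2\tau'/\tau$ translates of $J_\tau(t)$, we obtain
\begin{equation}\label{eq:triv}
E(\lambda,\tau)\lesssim\lambda,\qquad\qquad E(\lambda,\tau')\leq2E(\lambda,\tau)\quad\text{for }\tau\leq\tau'\leq1.
\end{equation}
The averaged fields are controlled by $E$ through duality.

\begin{Lem}\label{LemD}
For all $\lambda$ and $0<\ell\leq1$,
\[ D(\lambda,\ell)\lesssim\ell+\ell^2\sum_\mu\min(\mu,\lambda)\mu^{-s-1/2}E(\mu,\ell)^{1/2}. \]
\end{Lem}
\begin{proof}
Write $J=J_\ell(t_0)$. By Minkowski's inequality,
\[ N_\lambda(t_0,\ell)\leq\sqrt\ell\,\|F(\cdot,X)\|_{L^2(J,\V)}+\sqrt\ell\sum_\mu\min(\mu,\lambda)\|a_\mu(t_0,\cdot)\|_{L^2(J)}. \]
The first term vanishes unless $t_0\in[-1,T+1]$. By Cauchy--Schwarz in $(t_0,\eta)$, it contributes $O(\ell)$ to $D$.

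For the other terms, let $\Hh:=L^2(J,H^m(B_2,\V))$. For $r\in J$, let $G(r,x)\in\Hh$ be the function of $(t,y)$ equal to $\operatorname{sgn}(t-t_0)F_\mu(r,x+y/\mu)$ if $r$ lies between $t_0$ and $t$, and to $0$ otherwise. Then $P_\mu G=G$ and
\[ \|a_\mu(t_0,\cdot)\|_{L^2(J)}=\Big\|\int_JG(r,X(r))\dr r\Big\|_\Hh,\qquad \|G\|_{L^2(J\times\R^d,\Hh)}\lesssim\sqrt\ell\,\|F_\mu\|_{L^2(J\times\R^d,\V)}, \]
the last bound being Bernstein's inequality. Let $h$ be the unit vector in the direction of $\int_JG(r,X(r))\dr r$, or $0$ if this integral vanishes. Since $G=0$ for $r\notin[0,T]$,
\[ \int\|a_\mu(t_0,\cdot)\|_{L^2(J)}\dr\eta=\int_J\int_{\R^d}\langle G,P_\mu\rho^h_r\rangle\dr x\dr r\lesssim\sqrt\ell\,\|F_\mu\|_{L^2(J\times\R^d,\V)}\,e_\mu(J)^{1/2}. \]
By Cauchy--Schwarz and \eqref{eq:LP}, the integral in $t_0$ of the right hand side is $O\big(\ell\,\mu^{-s}(\ell E(\mu,\ell)/\mu)^{1/2}\big)$. The result follows.
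\end{proof}

\section{Stability of the characteristics}\label{SecStab}

\subsection{Estimates on the relative motion}
Let $Z,Z'$ be two trajectories retained in Section \ref{SubLoc}, possibly for two different flows. Quantities attached to $Z'$ carry a prime. Given $\lambda$ and $0<\ell\leq1$, set
\[ y:=X'-X,\qquad \varrho(t):=|y(t)|+\ell|\dot y(t)|+\lambda^{-1}. \]

\begin{Lem}\label{LemDiag}
Fix $t_0\in\R$ and let $L(t):=(L_\lambda+L'_\lambda)(t_0,t)$ and $N:=(N_\lambda+N'_\lambda)(t_0,\ell)$. For $|t-t_0|\leq\ell$,
\begin{align*}
|y(t)-y(t_0)-(t-t_0)\dot y(t_0)|&\lesssim Ne^{CN}\varrho(t_0),\\
\ell|\dot y(t)-\dot y(t_0)|&\lesssim\big(N+\ell L(t)\big)e^{CN}\varrho(t_0).
\end{align*}
\end{Lem}
\begin{proof}
We may assume $N<\infty$, and we omit the argument $t_0$ in $A_\mu$ and $a_\mu$. Let $\chi\in C_c^\infty(B_2)$ be equal to $1$ on $B_1$. For $Y\in\R^d$, define
\[ \Theta(t,Y):=\sum_\mu\big[A'_\mu(t,0)-A_\mu(t,0)\big]+\sum_{\mu\leq\lambda}\chi(\mu Y)\big[A_\mu(t,Y)-A'_\mu(t,0)\big]\in\V. \]
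The first sum equals $\int_{t_0}^t[F(r,X')-F(r,X)]\dr r$, and the second one is finite. Hence $\Theta$ is absolutely continuous in $t$ with values in $C^1_b(\R^d,\V)$, and $\Theta(t_0,\cdot)=0$. As $X+y=X'$, the time derivative of the second sum vanishes at $Y=y(t)$, so that
\[ (\partial_t\Theta)(t,y(t))=F(t,X'(t))-F(t,X(t))\qquad\text{in }\V. \]
The terms with $\mu\leq\lambda$ cancel at $Y=0$. We then get from \eqref{eq:Sob} that $\|\Theta(t,0)\|_\V\lesssim L(t)/\lambda$ and $\|\nabla_Y\Theta(t,Y)\|_\V\lesssim L(t)$. With $\bar y:=|y|+\lambda^{-1}$, this implies $\|\Theta(t,y(t))\|_\V\lesssim L\bar y$.

We now introduce the corrected velocity $w(t):=\dot y(t)-\Theta(t,y(t))(V(t))$. It is absolutely continuous, $w(t_0)=\dot y(t_0)$, and
\[ \dot w=F(t,X',V')-F(t,X',V)-\dot y\cdot\nabla_Y\Theta-\dot V\cdot\nabla_v\Theta. \]
Since $\V\subset C^1_b$ and $\|F(t,X)\|_\V+\|F(t,X')\|_\V\leq L$, we have $|\dot w|\lesssim L|\dot y|+L^2\bar y$. Therefore
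\begin{equation}\label{eq:syst}
|\dot y-w|\lesssim L\bar y,\qquad\qquad|\dot w|\lesssim L|w|+L^2\bar y.
\end{equation}
We diagonalise this system approximately by setting
\[ \mathcal G:=|w|+b\,\bar y,\qquad\qquad b:=(1+N)/\ell. \]
Then $|\dot{\mathcal G}|\lesssim(L+b+L^2/b)\mathcal G$. On $J_\ell(t_0)$, we have $\int L\leq\sqrt2N$ and $\int L^2\leq N^2/\ell$, so the integral of this coefficient is $O(1+N)$. As $\mathcal G(t_0)\leq b\varrho(t_0)$, Gr\"onwall's inequality yields
\[ \bar y(t)+\ell|w(t)|\lesssim e^{CN}\varrho(t_0). \]
Inserting this into \eqref{eq:syst}, we find
\[ \ell|w(t)-w(t_0)|\lesssim(N+N^2)e^{CN}\varrho(t_0),\qquad \ell|\dot y(t)-w(t)|\lesssim\ell L(t)e^{CN}\varrho(t_0). \]
This proves the second estimate, after increasing $C$. The first one follows by integration.
\end{proof}

\begin{Rq}
It is essential that $b$ depends on the trajectories. The choice $b=1/\ell$ would give $e^{CN^2}$, whereas Lemma \ref{LemD} only controls the first moment of $N$.
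\end{Rq}

\subsection{A Morawetz inequality for pairs of trajectories}
Fix $\lambda\geq2$ and a function $h$ as in Section \ref{SubAve}. For a kernel $K$ on $\R^d_x\times\R^d_u$, let
\[ Q_t[K]:=\iint K\big(Z'(t)-Z(t)\big)\langle h(Z),h(Z')\rangle\dr\eta\dr\eta=\iint K(z'-z)\langle g_t(z),g_t(z')\rangle\dr z\dr z'. \]
Note that $|Q_t[K]|\lesssim\|K\|_{L^1}$.

Let $\phi\in C_c^\infty(B_{1/2})$ be even and nonnegative with integral $1$, so that $\widehat\phi\geq1/2$ on $B_1$, and set $\psi:=\phi*\phi$. Let $\zeta\in C_c^\infty(B_1)$ be radial, nonnegative, and normalised by $\int_0^\infty\sigma^{-d-2}\zeta(u/\sigma)\dr\sigma=|u|^{-d-1}$. We define
\[ \mm(x,u):=-\zeta(u)\,u\cdot\nabla\psi(x),\qquad\nn:=u\cdot\nabla_x\mm,\qquad K^\sigma(x,u):=\lambda^d\sigma^{-d}K(\lambda x,u/\sigma)\quad\text{for }K\in\{\mm,\nn\}. \]
To the velocity scale $\sigma>0$, we always associate the time $\ell:=1/(\lambda\sigma)$. It is the duration of an encounter at distance $1/\lambda$. With $S_p(x,u):=(x+pu,u)$, we have
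\begin{equation}\label{eq:free}
\nn^\sigma\circ S_p=\ell\,\partial_p\big(\mm^\sigma\circ S_p\big).
\end{equation}

\begin{Lem}\label{LemPos}
For all $t\in\R$,
\[ \|P_\lambda\rho_t^h\|_{L^2}^2\lesssim\int_0^\infty Q_t[\nn^\sigma]\dr\sigma,\qquad\qquad\int_0^\infty\big|Q_t[\mm^\sigma]\big|\frac{\mathrm d\sigma}\sigma\lesssim1. \]
\end{Lem}
\begin{proof}
With $\omega=u/|u|$, we have $\int_0^\infty\nn^\sigma\dr\sigma=-\lambda^d|u|^{1-d}(\partial_\omega^2\psi)(\lambda x)$. This kernel is locally integrable and $g_t$ has bounded velocity support, so Fubini's theorem applies. Set $\phi_\omega:=\lambda^d(\partial_\omega\phi)(\lambda\,\cdot)$. As $\phi_\omega$ is odd,
\[ -\lambda^d(\partial^2_\omega\psi)(\lambda(x'-x))=\int\phi_\omega(x''-x)\phi_\omega(x''-x')\dr x''. \]
Using polar coordinates in $u$, we obtain
\[ \int_0^\infty Q_t[\nn^\sigma]\dr\sigma=\frac12\int_{\mathbb S^{d-1}}\int_{\R^d}\int_{\omega^\perp}\Big\|\int_\R(\phi_\omega*_xg_t)(x,v+p\omega)\dr p\Big\|^2\dr v\dr x\dr\omega. \]
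Only $|v|\leq R$ contributes. By Cauchy--Schwarz on $\omega^\perp$ and Plancherel's theorem, the right hand side controls
\[ \int_{\mathbb S^{d-1}}\|\phi_\omega*\rho_t^h\|_{L^2}^2\dr\omega=c\int|\xi/\lambda|^2\,\widehat\phi(\xi/\lambda)^2\,\|\widehat{\rho^h_t}(\xi)\|^2\dr\xi\gtrsim\|P_\lambda\rho^h_t\|_{L^2}^2. \]
For the second estimate, $\mm$ is smooth, compactly supported and odd in $u$. Hence
\[ |\widehat{\mm^\sigma}(\xi,\xi')|\lesssim\min\big(\sigma|\xi'|,(\sigma|\xi'|)^{-1}\big), \]
whose integral against $\mathrm d\sigma/\sigma$ is bounded. We conclude by Plancherel's theorem, since $\|g_t\|_{L^2}\lesssim1$.
\end{proof}

The next result states that, over the duration of an encounter, $Q_t$ evolves almost as in the absence of a force.

\begin{Lem}\label{LemErr}
Let $K\in\{\mm,\nn\}$, $\ell\leq\tau\leq1$ and $J=J_\tau(t_*)$. Then
\[ \frac1\ell\int_{2J}\int_{-\ell}^\ell\big|Q_{t+p}[K^\sigma]-Q_t[K^\sigma\circ S_p]\big|\dr p\dr t\lesssim\int_{3J}\int N_\lambda(t,\ell)\dr\eta\dr t. \]
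\end{Lem}
\begin{proof}
For a pair of trajectories and $|t'-t|\leq\ell$, let
\[ \Delta(t,t'):=\lambda|y(t')-y(t)-(t'-t)\dot y(t)|+\lambda\ell|\dot y(t')-\dot y(t)|, \]
and note that $\Delta(t,t')\leq2\Delta(t',t)$. Let $\mathcal P_t$ be the set of pairs such that $|y(t)|\leq2/\lambda$ and $|\dot y(t)|\leq\sigma$. Since $K$ is Lipschitz and supported in $B_1\times B_1$, we have, for $t'=t+p$,
\[ \big|K^\sigma\big((y,\dot y)(t')\big)-K^\sigma\big(S_p(y,\dot y)(t)\big)\big|\lesssim\lambda^d\sigma^{-d}\Big(\mathbf 1_{\mathcal P_t}\min\big(1,\Delta(t,t')\big)+\mathbf 1_{\mathcal P_{t'}}\min\big(1,\Delta(t',t)\big)\Big). \]
On $\mathcal P_t$, we have $\varrho(t)\leq4/\lambda$. Applying Lemma \ref{LemDiag} with $t_0=t$, and distinguishing the cases $N\leq1$ and $N>1$, we get
\[ \min\big(1,\Delta(t,t')\big)\lesssim(N_\lambda+N'_\lambda)(t,\ell)+\ell(L_\lambda+L'_\lambda)(t,t')\qquad\text{on }\mathcal P_t. \]
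The same holds with $t$ and $t'$ exchanged. Each term on the right hand side depends on a single trajectory. When this trajectory is fixed, the set of its partners in $\mathcal P_t$ has $\eta$-measure $O(\lambda^{-d}\sigma^d)$, by the bound on the density of $Z(t)$. Consequently,
\[ \big|Q_{t'}[K^\sigma]-Q_t[K^\sigma\circ S_p]\big|\lesssim\int\big[N_\lambda(t,\ell)+N_\lambda(t',\ell)+\ell L_\lambda(t,t')+\ell L_\lambda(t',t)\big]\dr\eta. \]
It remains to integrate over $t,t'\in3J$ with $|t-t'|\leq\ell$, and to use \eqref{eq:CS}.
\end{proof}

\begin{Pro}\label{ProMor}
For $\lambda\geq2$ and $0<\tau\leq1$,
\[ E(\lambda,\tau)\lesssim\frac1\tau+\int_{\lambda^{-2}}^\tau D(\lambda,\ell)\frac{\mathrm d\ell}{\ell^2}, \]
where the integral is understood as $0$ if $\tau\leq\lambda^{-2}$.
\end{Pro}
\begin{proof}
Let $J=J_\tau(t_*)$ and choose $\vartheta\in C_c^\infty(2J)$ with $\mathbf 1_J\leq\vartheta\leq1$ and $|\vartheta^{(j)}|\lesssim\tau^{-j}$. We have $|Q_t[\nn^\sigma]|\lesssim1$. As relative velocities are bounded by $2R$, we also have $|Q_t[\nn^\sigma]|\lesssim\sigma^{-d-2}$. Thus, in Lemma \ref{LemPos}, the ranges $\sigma\leq1/(\lambda\tau)$ and $\sigma\geq\lambda$ contribute $O(1/(\lambda\tau))$. Changing variables from $\sigma$ to $\ell$ in the remaining range, we obtain
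\begin{equation}\label{eq:M1}
\lambda\int_J\|P_\lambda\rho_t^h\|_{L^2}^2\dr t\lesssim1+\int_{\lambda^{-2}}^\tau\Big|\int\vartheta(t)Q_t[\nn^\sigma]\dr t\Big|\frac{\mathrm d\ell}{\ell^2}.
\end{equation}
Let $\beta\in C_c^\infty((-1,1))$ be an even probability density and $\beta_\ell:=\ell^{-1}\beta(\cdot/\ell)$. Since $\|\vartheta*\beta_\ell-\vartheta\|_{L^1}\lesssim\ell^2/\tau$,
\[ \int\vartheta(t)Q_t[\nn^\sigma]\dr t=\iint\vartheta(t)\beta_\ell(p)Q_{t+p}[\nn^\sigma]\dr p\dr t+O(\ell^2/\tau). \]
By \eqref{eq:free},
\[ \int\beta_\ell(p)Q_t[\nn^\sigma\circ S_p]\dr p=-\ell\int\beta_\ell'(p)Q_t[\mm^\sigma\circ S_p]\dr p. \]
As $|\beta_\ell|+\ell|\beta'_\ell|\lesssim1/\ell$, we can apply Lemma \ref{LemErr} to both sides. This gives
\[ \int\vartheta(t)Q_t[\nn^\sigma]\dr t=-\ell\int(\vartheta'*\beta_\ell)(t)Q_t[\mm^\sigma]\dr t+O\Big(\frac{\ell^2}\tau+\int_{3J}\int N_\lambda(t,\ell)\dr\eta\dr t\Big). \]
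We insert this into \eqref{eq:M1}. Since $|\vartheta'*\beta_\ell|\lesssim\tau^{-1}\mathbf 1_{3J}$, the first term contributes $O(1)$ by the second estimate of Lemma \ref{LemPos}. So does the term $\ell^2/\tau$. Taking the supremum over $h$, we arrive at
\[ \lambda\,e_\lambda(J)\lesssim1+\int_{\lambda^{-2}}^\tau\int_{3J}\int N_\lambda(t,\ell)\dr\eta\dr t\frac{\mathrm d\ell}{\ell^2}. \]
We conclude by integrating over $t_*\in[-1,T+1]$ and dividing by $\tau$.
\end{proof}

\subsection{Estimates for velocity averages}
We now combine Lemma \ref{LemD} with Proposition \ref{ProMor}.

\begin{Pro}\label{ProE}
For all $\lambda$ and $0<\tau\leq1$, we have $E(\lambda,\tau)\lesssim\tau^{-1}+k_\lambda\lambda^{(1-2s)/3}$.
\end{Pro}
\begin{proof}
For $0<\epsilon<1$, let
\[ \Lambda_\lambda:=k_\lambda\lambda^{(1-2s)/3}+\epsilon\lambda,\qquad\qquad\mathbf S:=\sup_{\lambda,\;0<\tau\leq1}\frac{E(\lambda,\tau)}{\tau^{-1}+\Lambda_\lambda}. \]
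By \eqref{eq:triv}, $\mathbf S$ is finite. It suffices to bound it independently of $\epsilon$.

Let $\lambda\geq2$ and $\ell\leq\tau\leq1/\Lambda_\lambda$. Since $\Lambda_\mu\lesssim\Lambda_\lambda\max(1,\mu/\lambda)$, we have $E(\mu,\ell)\lesssim\mathbf S\,\ell^{-1}\max(1,\mu/\lambda)$. Lemma \ref{LemD} then gives
\[ D(\lambda,\ell)\lesssim\ell+\sqrt{\mathbf S}\,\ell^{3/2}\Big(\sum_{\mu\leq\lambda}\mu^{1/2-s}+\lambda^{1/2}\sum_{\mu>\lambda}\mu^{-s}\Big)\lesssim\ell+\sqrt{\mathbf S}\,\ell^{3/2}k_\lambda\lambda^{1/2-s}. \]
By Proposition \ref{ProMor},
\[ E(\lambda,\tau)\lesssim\tau^{-1}+k_\lambda+\sqrt{\mathbf S}\,\tau^{1/2}k_\lambda\lambda^{1/2-s}\lesssim(1+\sqrt{\mathbf S})\tau^{-1}, \]
where we used $k_\lambda\leq\tau^{-1}$ and $k_\lambda\lambda^{1/2-s}\leq\Lambda_\lambda^{3/2}\leq\tau^{-3/2}$.

For $\tau\geq1/\Lambda_\lambda$, \eqref{eq:triv} yields $E(\lambda,\tau)\leq2E(\lambda,1/\Lambda_\lambda)\lesssim(1+\sqrt{\mathbf S})\Lambda_\lambda$. Finally, $E(1,\tau)\lesssim1$. Hence $\mathbf S\lesssim1+\sqrt{\mathbf S}$, and $\mathbf S\lesssim1$.
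\end{proof}

\subsection{Proof of the stability estimate}
We take $s=1/2$ and prove Theorem \ref{Th}(a). Choose $\lambda$ such that $\delta\leq1/\lambda<2\delta$, and set $\ell:=k_\lambda^{-3/4}$. For each of the two marginals of $\pi$, Lemma \ref{LemD} and Proposition \ref{ProE} provide
\begin{equation}\label{eq:Dfin}
D(\lambda,\ell)\lesssim\ell+\ell^2\sum_\mu\min(1,\lambda/\mu)\big(\ell^{-1}+k_\mu\big)^{1/2}\lesssim\ell+\ell^2k_\lambda^{3/2}\lesssim1.
\end{equation}
Given a pair of trajectories, write $N(t):=(N_\lambda+N'_\lambda)(t,\ell)$ and $L:=L_\lambda+L'_\lambda$. According to Lemma \ref{LemDiag}, for $t\leq t'\leq t+\ell$,
\[ |y(t')|+\lambda^{-1}\lesssim e^{CN(t)}\varrho(t),\qquad\qquad\varrho(t')\lesssim e^{CN(t)}\big(1+\ell L(t,t')\big)\varrho(t). \]
We iterate these bounds on the grid $t_j:=(j-\theta)p$, $j\geq0$, where $\theta\in[0,1]$ and $p\in[\ell/2,\ell]$. The motion is free for negative times, so $\varrho(t_0)\lesssim\delta$. Hence
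\[ \log\Big(1+\delta^{-1}\sup_{[0,T]}|y|\Big)\lesssim\sum_{t_j\leq T}\big[1+N(t_j)+\ell L(t_j,t_j+p)\big]. \]
Averaging in $\theta$ turns the sum into $p^{-1}\int_{-p}^T\mathrm dt$. Averaging then in $p$ and using \eqref{eq:CS}, we obtain
\[ \log\Big(1+\delta^{-1}\sup_{[0,T]}|y|\Big)\lesssim\frac1\ell\Big(1+\int_\R N(t)\dr t\Big). \]
Integrating against $\pi$ and applying \eqref{eq:Dfin} gives \eqref{eq:stab}, since $1/\ell\lesssim|\log\delta|^{3/4}$. \qed

\section{Consequences for the Vlasov equation}

\subsection{Uniqueness and existence}
Let $\eta,\eta'$ be generalised flows with the same initial density $f_0$. We disintegrate them with respect to the initial point and set
\[ \pi:=\int\eta_z\otimes\eta'_z\,f_0(z)\dr z. \]
The restriction $\pi_R$ of $\pi$ to the pairs of trajectories that remain in $B_R$ satisfies the assumptions of Theorem \ref{Th}(a) for every $\delta$. Thus, for $\epsilon>0$,
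\[ \pi_R\big(\sup|X-X'|>\epsilon\big)\leq\frac{C|\log\delta|^{3/4}}{\log(1+\epsilon/\delta)}\xrightarrow[\delta\to0]{}0. \]
Letting $R\to\infty$, we get $X=X'$, and then $Z=Z'$, $\pi$-almost everywhere. So $\eta_z$ and $\eta'_z$ are the same Dirac mass for $f_0\mathrm dz$-almost every $z$. Together with the superposition principle, this proves Theorem \ref{Th}(b).

Part (c) now follows by standard arguments \cite{AC}, which we recall. Let $F^\epsilon$ be a mollification of $F$ in $z$. It is locally Lipschitz and grows at most linearly, with constants in $L^1_t$. The associated solutions to \eqref{Vl} with datum $f_0$ satisfy
\[ \|f^\epsilon(t)\|_{L^1}=\|f_0\|_{L^1},\qquad\|f^\epsilon(t)\|_{L^\infty}\leq e^{K}\|f_0\|_{L^\infty},\qquad K:=\|\nabla_v\cdot F\|_{L^1_tL^\infty_z}. \]
As $F^\epsilon\to F$ in $L^1_{\mathrm{loc}}$, a subsequence converges weakly-$*$, for every $t$, to a bounded solution.

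For $f_0=\mathbf 1_{B_n}$, the superposition principle and (b) select one trajectory from almost every point of $B_n$. By (b), these selections are compatible as $n$ varies. They define a regular Lagrangian flow $\mathbf Z$ with constant $e^K$. For any regular Lagrangian flow and any $f_0$, the image of $f_0\mathrm dz$ in $\Gamma$ is a generalised flow. Hence (b) also gives the uniqueness of $\mathbf Z$ and the formula $f(t)=\mathbf Z(t,\cdot)_\#f_0$.

If $\nabla_v\cdot F=0$, weak lower semicontinuity yields $\|f(t)\|_{L^p}\leq\|f_0\|_{L^p}$ for all $p$. The assumptions are invariant under time reversal, so equality holds by uniqueness. The images of $f(t)\mathrm dz$ under $f(t)$, and of $f_0\mathrm dz$ under $f_0$, are then compactly supported measures with the same moments. They coincide, which proves equimeasurability. \qed

\subsection{Proofs of Theorem \ref{ThAve} and Corollary \ref{CorRiesz}}
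A compactly supported bounded solution is represented by an $(M,R)$-flow. Taking $h=1$ and applying Proposition \ref{ProE} with $\tau=1$, we obtain
\[ \|P_\lambda\rho\|^2_{L^2([0,T]\times\R^d)}\lesssim\lambda^{-1}E(\lambda,1)\lesssim k_\lambda\lambda^{-\frac{2(1+s)}3}, \]
which is Theorem \ref{ThAve}.

For the corollary, let $\nu:=d-1-\alpha>0$. The force is bounded, because $\nabla|x|^{-\alpha}\in L^1+L^\infty$ and $\rho\in L^\infty_t(L^1\cap L^\infty)$. The map $\rho\mapsto F$ is a Fourier multiplier of modulus $c|\xi|^{-\nu}$. Thus $P_1F$ is smooth in $x$ with bounded derivatives, and $\|P_\lambda F\|_{L^2}\lesssim\lambda^{-\nu}\|P_\lambda\rho\|_{L^2}$ for $\lambda\geq2$. In particular, $F\in\B^s$ for $s=\min(\nu,1/2)$.

Assume that $F\in\B^s$ with $s\leq1/2$. Since $(1+s)/3\geq s$, Theorem \ref{ThAve} gives $\|P_\lambda F\|_{L^2}\lesssim\lambda^{-s-\nu/2}$ for $\lambda\geq2$. Hence $F\in\B^{s'}$ with $s'=\min(s+\nu/2,1/2)$. After finitely many steps we reach $F\in\B^{1/2}$, and Theorem \ref{Th}(c) applies. \qed

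\section{Instabilities}

We prove Theorem \ref{ThInsta}. The mechanism is related to stochastic acceleration \cite{KP}. Particles cross a sequence of thin slabs, each of which amplifies the deviation created by the previous one.

It suffices to treat $d=2$, as further variables can be left in free motion. All the trajectories below stay in a fixed ball, so the potential can be cut off at the end. We write $x=(r,q)$ and $v=(v_1,v_2)$.

\subsection{Preliminary estimates}
Let $a:=1/2-s$ and
\[ \lambda_n:=2^n,\qquad\tau_n:=\lambda_n^{-\frac{5a}6},\qquad\kappa_n:=\lambda_n^{-s}\sqrt{\tau_n/\lambda_n}=\lambda_n^{-1+\frac{7a}{12}},\qquad\epsilon_n:=\lambda_n\tau_n\kappa_n=\lambda_n^{-\frac a4}. \]
Let $\chi\in C_c^\infty((-3,3))$ be equal to $1$ on $[-2,2]$. We take independent random variables $r_n$, uniform in the middle third of $[\frac1{n+1},\frac1n]$, and $\theta_n$, uniform in $[0,2\pi]$. Define
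\[ U_n(r,q):=\lambda_n^{-1-s}\chi\Big(\frac{r-r_n}{\tau_n}\Big)\sin\Big(\lambda_nq-\lambda_n\frac{(r-r_n)^2}{2\tau_n}+\theta_n\Big),\qquad U:=\sum_{n\geq n_0}U_n. \]
Below, $n_0$ is large and the constants do not depend on it. The slab $\{|r-r_n|\leq3\tau_n\}$ is contained in $\{\frac1{n+1}<r<\frac1n\}$. Since $|\nabla^jU_n|\lesssim\lambda_n^{j-1-s}$ for $j\leq2$, we have $U\in C^{1,s}$. Moreover, $U$ is smooth outside $\{r=0\}$.

\begin{Lem}\label{LemKick}
Consider a particle which reaches the $n$-th slab along the line $q=q_*+\varsigma(r-r_n)$, with $9/10\leq v_1^{\mathrm{in}}\leq21/10$ and $|v_2^{\mathrm{in}}|\leq1/5$. It crosses the slab with $v_1\geq1/2$, leaves with the same speed, and
\[ v_2^{\mathrm{out}}-v_2^{\mathrm{in}}=-\frac{\sqrt{2\pi}}{v_1^{\mathrm{in}}}\,\kappa_n\cos(\theta_n+\alpha)+O(\kappa_n\epsilon_n),\qquad\alpha:=\lambda_nq_*+\frac{\lambda_n\tau_n\varsigma^2}2-\frac\pi4. \]
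\end{Lem}
\begin{proof}
We omit the index on $\lambda,\tau,\kappa,\epsilon,\theta$. The force is $O(\lambda^{-s})$. By a continuity argument, the particle crosses the slab with $v_1\geq1/2$, and $v$ has total variation $O(\tau\lambda^{-s})=O(\epsilon)$ during the crossing. We use $r$ as a parameter. Then $|q''|\lesssim\lambda^{-s}$ and
\[ \frac{\mathrm dv_2}{\mathrm dr}=-\frac{\lambda^{-s}}{v_1}\chi\Big(\frac{r-r_n}\tau\Big)\cos\varphi,\qquad\varphi(r):=\lambda q(r)-\lambda\frac{(r-r_n)^2}{2\tau}+\theta,\qquad|\varphi''|\geq\frac\lambda{2\tau}. \]
Recall van der Corput's lemma \cite[Chapter~VIII]{Stein}: if $|\varphi''|\geq K$ on an interval $I$, then
\[ \Big|\int_Ie^{i\varphi}G\Big|\lesssim K^{-1/2}\big(\|G\|_{L^\infty}+\|G'\|_{L^1}\big). \]
It gives $|v_2-v_2^{\mathrm{in}}|\lesssim\kappa$ throughout the slab. The energy $|v|^2/2+U_n$ is conserved and $|U_n|\lesssim\kappa$, so $|v_1-v_1^{\mathrm{in}}|+|q'-\varsigma|\lesssim\kappa$ as well.

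Let $\varphi_0$ be the phase along the incoming line. The difference $\varphi-\varphi_0$ vanishes at the entrance of the slab and has total variation $O(\lambda\tau\kappa)=O(\epsilon)$. Applying van der Corput's lemma to $\varphi_0$, with $G=\chi\cdot(e^{i(\varphi-\varphi_0)}/v_1-1/v_1^{\mathrm{in}})$, we get
\[ v_2^{\mathrm{out}}-v_2^{\mathrm{in}}=-\frac{\lambda^{-s}}{v_1^{\mathrm{in}}}\operatorname{Re}\int\chi\Big(\frac{r-r_n}\tau\Big)e^{i\varphi_0}\dr r+O(\kappa\epsilon). \]
Now $\varphi_0=\theta+\alpha+\frac\pi4-\frac\lambda{2\tau}(r-r_n-\tau\varsigma)^2$ and $|\varsigma|\leq1$. Removing $\chi$ costs $O(1/\lambda)$, by one integration by parts, and leaves the Fresnel integral $\sqrt{2\pi\tau/\lambda}\,e^{i(\theta+\alpha)}$. We conclude since $\lambda^{-1-s}\leq\kappa\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{ThInsta}}
Let
\[ \Omega:=\{-1\leq r\leq-1/2,\ |q|\leq1,\ 1\leq v_1\leq2,\ |v_2|\leq1/10\}. \]
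For $z\in\Omega$ and $N\geq n_0$, let $Z^N(\cdot,z)$ be the trajectory in the smooth potential $\sum_{n_0\leq n\leq N}U_n$. It meets the slabs in the order $N,N-1,\dots,n_0$. As $\sum_{n\geq n_0}\kappa_n$ is small, Lemma \ref{LemKick} applies at each of them, and all have been crossed at time $4$.

Fix $z$ and $N>n_0$. Let $\mathbf d_n$ be the difference between the values of $v_2$ for $Z^N$ and $Z^{N-1}$ after the $n$-th slab, and let $\mathcal A_n$ be the event $\{|\mathbf d_n|\geq\kappa_n\epsilon_n\}$. We claim that
\begin{equation}\label{eq:proba}
\mathbb P(\mathcal A_N^c)\lesssim\epsilon_N^{1/3},\qquad\qquad\mathbb P(\mathcal A_n^c\cap\mathcal A_{n+1})\lesssim\epsilon_n^{1/3}\quad\text{for }n_0\leq n<N.
\end{equation}
Let $n<N$ and condition on the random variables of index larger than $n$. This fixes $\mathbf d_{n+1}$ and the two incoming lines and velocities. By Lemma \ref{LemKick},
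\[ \mathbf d_n=\mathbf d_{n+1}-\kappa_n\operatorname{Re}(e^{i\theta_n}\mathfrak z)+O(\kappa_n\epsilon_n),\qquad\mathfrak z=c_1e^{i\alpha_1}-c_2e^{i\alpha_2},\qquad c_1,c_2\geq1. \]
Here $\mathfrak z$ does not depend on $\theta_n$, and $|\mathfrak z|\geq|\sin(\alpha_1-\alpha_2)|$. The phase $\alpha_1-\alpha_2$ is an affine function of $r_n$ with slope $\lambda_n(\varsigma_1-\varsigma_2)$. Both particles have the same speed, so $|\varsigma_1-\varsigma_2|\gtrsim|\mathbf d_{n+1}|$. On $\mathcal A_{n+1}$, the slope is therefore at least $c\lambda_n^{a/3}$ in absolute value. Since $r_n$ ranges over an interval of length comparable to $n^{-2}$, the phase covers at least a full period. Hence $|\mathfrak z|\leq\epsilon_n^{1/3}$ with conditional probability $O(\epsilon_n^{1/3})$.

Otherwise, $\mathcal A_n^c$ forces $\cos(\theta_n+\arg\mathfrak z)$ to lie in a given interval of length $O(\epsilon_n^{2/3})$. This has probability $O(\epsilon_n^{1/3})$. For $n=N$, only $Z^N$ is deflected, and the last argument applies with $\mathbf d_{N+1}=0$ and $|\mathfrak z|\geq1$. This proves \eqref{eq:proba}.

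Summing these bounds, we get $\mathbb P(\mathcal A_{n_0})\geq1/2$ for $n_0$ large, uniformly in $z$ and $N$. Set $c_0:=\kappa_{n_0}\epsilon_{n_0}$. By Fubini's theorem and the reverse Fatou lemma, there is a realisation of the random variables for which
\[ \limsup_{N\to\infty}\big|\{z\in\Omega:\ |Z^N(4,z)-Z^{N-1}(4,z)|\geq c_0\}\big|\geq|\Omega|/2. \]
Fix it, together with a subsequence attaining the upper limit. The trajectories are uniformly bounded and Lipschitz. Up to a further extraction, the images of $\mathbf 1_\Omega\mathrm dz$ under $(Z^N,Z^{N-1})$ thus converge weakly to a measure $\pi$ on $\Gamma\times\Gamma$.

The forces converge uniformly, so $\pi$ is concentrated on pairs of solutions to \eqref{N} with the same initial point. By Liouville's theorem, its marginals are $(1,R)$-flows for some $R$. The closed set $\{|Z(4)-Z'(4)|\geq c_0\}$ has $\pi$-measure at least $|\Omega|/2$. Consequently, there are disjoint closed balls $\mathcal O,\mathcal O'\subset\R^4$ such that
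\[ \pi\big(Z(4)\in\mathcal O,\ Z'(4)\in\mathcal O'\big)>0. \]
Restrict $\pi$ to this event. Its two marginals provide nonzero, compactly supported bounded solutions with the same initial datum. At time $4$, they are supported in $\mathcal O$ and $\mathcal O'$ respectively, so they are distinct. \qed

\begin{thebibliography}{99}
\bibitem{Amb} L. Ambrosio. Transport equation and Cauchy problem for $BV$ vector fields. \emph{Invent. Math.}, 158, 2004.
\bibitem{AC} L. Ambrosio and G. Crippa. Continuity equations and ODE flows with non-smooth velocity. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 144, 2014.
\bibitem{Big} L. Bigorgne. Global dynamics of Vlasov--wave systems without the null condition under exponential momentum decay. arXiv:2608.27053, 2026.
\bibitem{Bou} F. Bouchut. Renormalized solutions to the Vlasov equation with coefficients of bounded variation. \emph{Arch. Ration. Mech. Anal.}, 157, 2001.
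\bibitem{BD} F. Bouchut and L. Desvillettes. On two-dimensional Hamiltonian transport equations with continuous coefficients. \emph{Differential Integral Equations}, 14, 2001.
\bibitem{CG} R. Catellier and M. Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.}, 126, 2016.
\bibitem{CJ} N. Champagnat and P.-E. Jabin. Well posedness in any dimension for Hamiltonian flows with non $BV$ force terms. \emph{Comm. Partial Differential Equations}, 35, 2010.
\bibitem{CDL} G. Crippa and C. De Lellis. Estimates and regularity results for the DiPerna--Lions flow. \emph{J. Reine Angew. Math.}, 616, 2008.
\bibitem{Dep} N. Depauw. Non unicit\'e des solutions born\'ees pour un champ de vecteurs $BV$ en dehors d'un hyperplan. \emph{C. R. Math. Acad. Sci. Paris}, 337, 2003.
\bibitem{DLVM} R. J. DiPerna and P.-L. Lions. Global weak solutions of Vlasov--Maxwell systems. \emph{Comm. Pure Appl. Math.}, 42, 1989.
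\bibitem{DL} R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.}, 98, 1989.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, and R. Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.}, 76, 1988.
\bibitem{Hau} M. Hauray. On two-dimensional Hamiltonian transport equations with $L^p_{\mathrm{loc}}$ coefficients. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 20, 2003.
\bibitem{Iac} M. Iacobelli. A new perspective on Wasserstein distances for kinetic problems. \emph{Arch. Ration. Mech. Anal.}, 244, 2022.
\bibitem{JLT} P.-E. Jabin, H.-Y. Lin, and E. Tadmor. Commutator method for averaging lemmas. \emph{Anal. PDE}, 15, 2022.
\bibitem{JM} P.-E. Jabin and N. Masmoudi. DiPerna--Lions flow for relativistic particles in an electromagnetic field. \emph{Arch. Ration. Mech. Anal.}, 217, 2015.
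\bibitem{KP} H. Kesten and G. C. Papanicolaou. A limit theorem for stochastic acceleration. \emph{Comm. Math. Phys.}, 78, 1980.
\bibitem{LP} D. Lazarovici and P. Pickl. A mean field limit for the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.}, 225, 2017.
\bibitem{NN} P. T. Nam and T. T. Nguyen. Propagation of chaos with singular potentials: A weighted duality approach. arXiv:2611.25687, 2026.
\bibitem{Stein} E. M. Stein. \emph{Harmonic Analysis}. Princeton University Press, 1993.
\end{thebibliography}

\end{document}
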